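\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The Faber--Krahn inequality for hinged plates]{The Faber--Krahn inequality for the Hessian energy of a hinged plate in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hinged plate, Faber--Krahn inequality, second order Sobolev inequalities, comparison principle, Minkowski inequality, conformal deformation.}

\begin{abstract}
We prove that, in every dimension $n\geq2$, the ball minimizes the lowest eigenvalue of $\int_\Omega|D^2u|^2$ on $H^2(\Omega)\cap H^1_0(\Omega)$ among all open sets of given measure, and that it is the only minimizer up to null sets. This is the hinged plate problem for which Buoso and Lamberti showed that balls are critical. For $n\geq6$ we obtain the optimality of balls in all the corresponding Sobolev inequalities, up to the critical exponent. We also treat all nonnegative Poisson ratios when $n\leq5$, and we prove the Saint-Venant inequality for hinged plates in all dimensions and for all Poisson ratios.
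\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be a nonempty open set of finite measure, and let $\Omega^\#$ be a ball with $|\Omega^\#|=|\Omega|$. The Faber--Krahn inequality $\lambda_1(\Omega)\geq\lambda_1(\Omega^\#)$ for the Dirichlet Laplacian identifies the best constant in the Poincar\'e inequality on $H^1_0(\Omega)$ in terms of $|\Omega|$. When the gradient is replaced by second derivatives, the membrane becomes a plate, whose edge may be free, clamped or hinged. For free plates under tension the isoperimetric problem was solved by Chasman \cite{Ch}. For clamped plates it is known as Rayleigh's conjecture, and the answer is the following.

\medskip\noindent\textbf{Theorem A.} \textit{Among open sets of given measure, the ball minimizes the infimum of $\int_\Omega|D^2u|^2/\int_\Omega u^2$ over $H^2_0(\Omega)\setminus\{0\}$.}\medskip

This is due to Nadirashvili \cite{N} for $n=2$ and to Ashbaugh and Benguria \cite{AB} for $n=2,3$. The remaining dimensions are treated in recent preprints of Suragan \cite{Su} ($n=4,5$) and of Dai, Sun and Zhang \cite{DSZ1,DSZ2} ($n\geq4$).

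A hinged, or simply supported, plate is held along its edge but may rotate there. Its energy space is $\cV(\Omega)=H^2(\Omega)\cap H^1_0(\Omega)$. For a Poisson ratio $-\frac1{n-1}<\sigma<1$, its bending energy and lowest eigenvalue are
\[
E_\sigma(u)=\int_\Omega\left((1-\sigma)|D^2u|^2+\sigma(\Delta u)^2\right)dx,\qquad
\Lambda_\sigma(\Omega)=\inf_{0\neq u\in\cV(\Omega)}\frac{E_\sigma(u)}{\|u\|_2^2},
\]
where $|D^2u|^2=\sum u_{ij}^2$. The case $\sigma=0$ is also called the biharmonic problem with intermediate boundary conditions. If $\Omega$ is smooth and bounded, and $H$ is the sum of the principal curvatures of $\partial\Omega$, then
\begin{equation}\label{1.1}
E_\sigma(u)=\int_\Omega(\Delta u)^2dx-(1-\sigma)\int_{\partial\Omega}Hu_\nu^2\,dS;
\end{equation}
see \cite{GGS} for background. Without the boundary integral one has the Navier problem, whose lowest eigenvalue is $\lambda_1(\Omega)^2$. With it, the problem no longer splits into two second order problems, and the subtracted term is not controlled by Schwarz symmetrization. Boundary terms of this kind can destroy the optimality of the ball, as happens for the quotient $\int_\Omega(\Delta u)^2/\int_{\partial\Omega}u_\nu^2$ \cite{K,BFG}. For hinged plates, Buoso and Lamberti \cite{BL1,BL2} obtained the following first order result; see also \cite{Bu}.

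\medskip\noindent\textbf{Theorem B.} \textit{Balls are critical points, under smooth volume preserving deformations, of the simple eigenvalues of $E_0$ on $\cV(\Omega)$ and of the elementary symmetric functions of the multiple ones.}\medskip

This leaves the global question: \textbf{does the ball minimize the lowest eigenvalue of the hinged plate?} Since $H^2_0(\Omega)$ is a proper subspace of $\cV(\Omega)$, Theorem A gives no lower bound here, and we have not found an answer in the literature. Our main result settles the question for the Hessian energy in all dimensions.

\begin{theorem}\label{T1}
Let $n\geq2$ and let $\Omega\subset\R^n$ be an open set of finite measure. Then $\Lambda_0(\Omega)\geq\Lambda_0(\Omega^\#)$. Explicitly,
\[
\int_\Omega|D^2u|^2dx\geq\kappa^4\left(\frac{|B_1|}{|\Omega|}\right)^{4/n}\int_\Omega u^2dx\qquad\text{for all }u\in H^2(\Omega)\cap H^1_0(\Omega),
\]
where $\kappa$ is the first positive root of the Bessel equation
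\begin{equation}\label{1.2}
\frac{J_{n/2}(\kappa)}{J_{n/2-1}(\kappa)}+\frac{I_{n/2}(\kappa)}{I_{n/2-1}(\kappa)}=\frac{2\kappa}{\beta}
\end{equation}
with $\beta=n-1$. If $\Lambda_0(\Omega)=\Lambda_0(\Omega^\#)$, then $\Omega$ is a ball up to a null set.
\end{theorem}

No regularity or convexity of $\Omega$ is assumed, and the eigenfunction may change sign. In dimensions six and higher, Theorem \ref{T1} is the case $q=2$ of a more general statement. Put
\[
S_q(\Omega)=\sup_{0\neq u\in\cV(\Omega)}\frac{\|u\|_{L^q(\Omega)}}{\|D^2u\|_{L^2(\Omega)}}.
\]

\begin{theorem}\label{T2}
Let $n\geq6$ and $1\leq q\leq\frac{2n}{n-4}$. Then $S_q(\Omega)\leq S_q(\Omega^\#)$ for every open set $\Omega$ of finite measure. If $q<\frac{2n}{n-4}$ and equality holds, then $\Omega$ is a ball up to a null set.
\end{theorem}

In the lower dimensions the proof also allows the Poisson ratio to vary.

\begin{theorem}\label{T3}
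Assume one of the following:
\begin{enumerate}
\item[(i)] $n=2$ or $3$, and $-\frac1{n-1}<\sigma<1$;
\item[(ii)] $n=4$ or $5$, and $0\leq\sigma<1$;
\item[(iii)] $n\geq6$ and $\frac{n-3}{n-1}\leq\sigma<1$.
\end{enumerate}
Then $\Lambda_\sigma(\Omega)\geq\Lambda_\sigma(\Omega^\#)$ for every open set $\Omega$ of finite measure, with equality only if $\Omega$ is a ball up to a null set. Moreover $\Lambda_\sigma(B_1)=\kappa^4$, where $\kappa$ is the first positive root of \eqref{1.2} with $\beta=(1-\sigma)(n-1)$.
\end{theorem}

We do not decide the eigenvalue problem for the nonzero Poisson ratios that are missing from this list. For the static problem no restriction is needed. The quantity
\[
C_\sigma(\Omega)=\sup_{0\neq u\in\cV(\Omega)}\frac{\|u\|_1^2}{E_\sigma(u)}
\]
is the largest compliance of the plate under loads bounded by $1$ in absolute value. Its clamped counterpart was studied by Ashbaugh, Bucur, Laugesen and Leylekian \cite{ABLL}.

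\begin{theorem}\label{T4}
Let $n\geq2$ and $-\frac1{n-1}<\sigma<1$. If $\Omega$ is open and $|\Omega|=|B_R|$, then
\[
C_\sigma(\Omega)\leq C_\sigma(B_R)=\frac{|B_1|R^{n+4}}{n(n+2)^2}\left(\frac1{1+(n-1)\sigma}+\frac1{n+4}\right),
\]
with equality only if $\Omega$ is a ball up to a null set.
\end{theorem}

Theorem \ref{T1} rests on two different arguments. For $n\leq5$ we test the Hessian against a matrix field adapted to the level sets of $|u|$. This combines Talenti's level set estimate \cite{Ta} with the Minkowski inequality of Agostiniani, Fogagnolo and Mazzieri \cite{AFM}; curvature integrals of level sets were used earlier in the symmetrization of Hessian equations \cite{Ts}. The method needs the radial bending moment of the eigenfunction of the ball to be monotone, a property that we verify in these dimensions. For $n\geq6$ we do not symmetrize. We produce an extremal function, deform it by the same conformal map on every sphere about a suitable center, and show that the trace of the second variation is negative unless the function is radial. Tracing a second variation over the conformal fields of a sphere is an idea of Lawson and Simons \cite{LS} and Xin \cite{X}, and the center is chosen as in Weinberger \cite{W}. To make this work for a hinged plate we integrate by parts only along the level sets, so that the curvature term in \eqref{1.1} never appears.

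The paper is arranged as follows. Section 2 introduces a class of functions that replaces the pairs $(\Omega,u)$. Section 3 contains the comparison principle, which is applied in Section 4 to Theorems \ref{T3} and \ref{T4}, and hence to Theorem \ref{T1} for $n\leq5$. In Section 5 we prove that an extremal function exists. Its symmetry, and with it Theorem \ref{T2} and the rest of Theorem \ref{T1}, is established in Section 6.

\section{Preliminaries}

Throughout, $B_r$ is the ball of radius $r$ about the origin, $\omega=n|B_1|$, and
\[
k=n-1,\qquad\beta=(1-\sigma)k\in(0,n),\qquad n-\beta=1+k\sigma.
\]
If $M^\circ$ denotes the trace free part of a symmetric matrix $M$, the integrand of $E_\sigma$ and its dual form are
\[
Q(M)=\frac\beta k|M^\circ|^2+\frac{n-\beta}n(\tr M)^2,\qquad
Q^*(P)=\frac k\beta|P^\circ|^2+\frac{(\tr P)^2}{n(n-\beta)},
\]
so that $P:M\leq Q^*(P)^{1/2}Q(M)^{1/2}$.

As in the treatment of the Robin problem by Bucur and Giacomini \cite{BG}, it is convenient to remove the domain from the problem. Let $\cH$ be the set of nonnegative $u\in H^1(\R^n)$ such that $V(u):=|\{u>0\}|<\infty$ and
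\begin{equation}\label{2.1}
D(u\nabla u)=\nabla u\otimes\nabla u+uT\qquad\text{in }\mathcal D'(\R^n)
\end{equation}
for some symmetric matrix field $T\in L^2(\R^n)$. We always take $T=0$ on $\{u=0\}$, which makes $T$ unique. It is the Hessian of $u$ on $\{u>0\}$, and we put $E_\sigma(u)=\int Q(T)\,dx$.

\begin{lemma}\label{L2.1}
If $|\Omega|<\infty$ and $u\in\cV(\Omega)$, then $|u|$, extended by zero, belongs to $\cH$, with $T=(\sgn u)D^2u$. In particular $E_\sigma(|u|)=E_\sigma(u)$.
\end{lemma}

\begin{proof}
The product of $u\in H^1_0(\Omega)$ and $\partial_iu\in H^1(\Omega)$ lies in $W^{1,1}_0(\Omega)$. Hence the zero extension of $u\nabla u=|u|\nabla|u|$ has derivative $\nabla u\otimes\nabla u+uD^2u$. Finally, $D^2u=0$ a.e.\ on $\{u=0\}\cap\Omega$.
\end{proof}

Let $u\in\cH$. On almost every line parallel to the $j$-th axis, $u$ and $u\nabla u$ are absolutely continuous. Their quotient $\nabla u$ is therefore locally absolutely continuous on the part of the line where $u>0$, with derivative $Te_j$. This has two consequences. First, $T=0$ a.e.\ on $\{\nabla u=0\}$, and in particular on each level set of $u$. Second, if $\eta$ and $Z$ are $C^1$ and $\eta$ vanishes near $0$, then $\eta(u)Z(x,\nabla u)$ belongs to $W^{1,1}(\R^n)$ as soon as it is integrable together with its formal derivatives, computed with $T$ in place of $D^2u$. We fix a smooth nondecreasing $\eta_1$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and write $\eta_\varepsilon(t)=\eta_1(t/\varepsilon)$.

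\begin{lemma}\label{L2.2}
Let $u\in\cH$ and $F(t)=-\int_{\{u>t\}}\tr T\,dx$ for $t\geq0$. Then $F$ is continuous, $0\leq F\leq\|\tr T\|_1$, and for all Borel functions $h\geq0$,
\begin{equation}\label{2.2}
\int h(u)|\nabla u|^2dx=\int_0^\infty h(t)F(t)\,dt.
\end{equation}
In particular $\|\nabla u\|_2^2\leq\|u\|_2\|\tr T\|_2$. Moreover, with $C=C(n)$,
\begin{equation}\label{2.3}
\int\eta_\varepsilon'(u)|\nabla u|^3dx+\|\nabla u\|_{2n/(n-1)}^2\leq C\|\nabla u\|_2\|T\|_2,
\end{equation}
and if $n\geq5$,
\begin{equation}\label{2.4}
\|u\|_{2n/(n-4)}\leq C\|T\|_2.
\end{equation}
\end{lemma}

\begin{proof}
$F$ is continuous because $T=0$ a.e.\ on each level set. For $h\in C_c(0,\infty)$ let $\psi(t)=\int_0^th$. Then $\int\dv(\psi(u)\nabla u)=0$ is exactly \eqref{2.2}. Hence $F\geq0$, and \eqref{2.2} extends to Borel functions.

The field $Z_L(\xi)=|\xi|\xi/(1+|\xi|/L)$ satisfies $|DZ_L|\leq2|\xi|$. Integrating the divergence of $\eta_\varepsilon(u)Z_L(\nabla u)$ and letting $L\to\infty$, we bound the first term of \eqref{2.3}. It follows that the gradient of $\eta_\varepsilon(u)|\nabla u|^2$ has $L^1$ norm at most $C\|\nabla u\|_2\|T\|_2$. The Sobolev inequality in $W^{1,1}$ then bounds the second term as $\varepsilon\to0$.

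Finally let $\gamma=n/(n-4)$ and $u_L=\min(u,L)$. By the Sobolev inequality for $u_L^{(\gamma+1)/2}\in H^1$ and \eqref{2.2},
\[
c\|u_L\|_{2\gamma}^{\gamma+1}\leq\gamma\int_{\{u<L\}}u^{\gamma-1}|\nabla u|^2=-\int u_L^\gamma\tr T\leq\|u_L\|_{2\gamma}^\gamma\|\tr T\|_2.
\]
Letting $L\to\infty$ gives \eqref{2.4}.
\end{proof}

Since $H^1_0(\Omega)$ embeds compactly in $L^2(\Omega)$ when $|\Omega|<\infty$, these lemmas show that $\Lambda_\sigma(\Omega)$ and $C_\sigma(\Omega)$ are attained. So is $S_q(\Omega)$ for $n\geq5$ and $q<2n/(n-4)$.

We shall use the volumetric Minkowski inequality of \cite{AFM}. It is proved there for $n\geq3$; for $n=2$ it says that a closed curve has total absolute curvature at least $2\pi$.

\medskip\noindent\textbf{Theorem C.} \textit{If $D\subset\R^n$ is a nonempty bounded open set with smooth boundary and $|D|=|B_r|$, then $\int_{\partial D}|H|\,dS\geq k\omega r^{n-2}$.}\medskip

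For $u\in\cH$ define $\rho(t)$ by $|\{u>t\}|=|B_{\rho(t)}|$. Let $\Pi(x)$ be the orthogonal projection onto $\nabla u(x)^\perp$ if $\nabla u(x)\neq0$, and let $\Pi(x)=0$ otherwise.

\begin{lemma}\label{L2.3}
For $u\in\cH$ and every Borel function $h\geq0$,
\[
\int h(u)\,|\Pi:T|\,dx\geq k\omega\int_0^{\|u\|_\infty}h(t)\rho(t)^{n-2}dt.
\]
\end{lemma}

\begin{proof}
Both sides are integrals of $h$ against Radon measures on $(0,\infty)$. We may thus assume $h\in C_c(2\varepsilon,\infty)$ for some $\varepsilon>0$. The function $w=u\eta_\varepsilon(u)$ is in $W^{2,1}(\R^n)$. It satisfies $h(w)=h(u)$, and $w=u$ and $D^2w=T$ on $\{u>2\varepsilon\}$. Choose $w_j\in C_c^\infty(\R^n)$ with $w_j\to w$ in $W^{2,1}$ and $(w_j,\nabla w_j)\to(w,\nabla w)$ a.e. Let $\Pi_j$ and $\rho_j$ be associated with $w_j$. Since $D^2w=0$ a.e.\ where $\nabla w=0$, dominated convergence gives
\[
\lim_j\int h(w_j)|\Pi_j:D^2w_j|=\lim_j\int h(w_j)|\Pi_j:D^2w|=\int h(u)|\Pi:T|.
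\]
On a regular level set of $w_j$ we have $|\Pi_j:D^2w_j|=|H||\nabla w_j|$. By the coarea formula, Sard's theorem and Theorem C,
\[
\int h(w_j)|\Pi_j:D^2w_j|\geq k\omega\int_0^{\max w_j}h(t)\rho_j(t)^{n-2}dt.
\]
As $\liminf_j\rho_j(t)\geq\rho(t)$ for $t>2\varepsilon$, Fatou's lemma finishes the proof.
\end{proof}

\section{A comparison principle for the bending energy}

In this section $0\neq u\in\cH$ and $V(u)\leq|B_1|$. The Schwarz symmetrization of $u$ is $v(|x|)$, where
\[
v(r)=\inf\{t\geq0:\rho(t)\leq r\},\qquad0<r\leq1.
\]
Thus $v(1)=0$, and $v(r)\leq t$ if and only if $\rho(t)\leq r$. In particular $\rho(v(r))=r$ whenever $v'(r)<0$. The first lemma is Talenti's estimate \cite{Ta} in our setting.

\begin{lemma}\label{L3.1}
The function $v$ is locally Lipschitz on $(0,1]$, and
\begin{equation}\label{3.1}
\omega r^k|v'(r)|\leq F(v(r))\qquad\text{for a.e. }r\in(0,1).
\end{equation}
If $v'<0$ a.e.\ and equality holds a.e.\ in \eqref{3.1}, then $\{u>0\}$ is a ball of radius $1$ up to a null set.
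\end{lemma}

\begin{proof}
Let $\mathsf P(t)$ be the perimeter of $\{u>t\}$. Take $r_1<r_2$ and $t_i=v(r_i)$. The set $\{t_2<u<t_1\}$ has measure at most $|B_{r_2}|-|B_{r_1}|$. The coarea formula, the Cauchy--Schwarz inequality and \eqref{2.2} therefore give
\begin{equation}\label{3.2}
\left(\int_{t_2}^{t_1}\mathsf P\,dt\right)^2\leq\left(|B_{r_2}|-|B_{r_1}|\right)\int_{t_2}^{t_1}F\,dt.
\end{equation}
By the isoperimetric inequality, $\mathsf P(t)\geq\omega r_1^k$ for $0<t<t_1$. Since $F$ is bounded and continuous, the Lipschitz property and \eqref{3.1} follow.

For a.e.\ $r$ with $v'(r)<0$, the value $v(r)$ is a Lebesgue point of $\mathsf P$, and \eqref{3.2} yields $\mathsf P(v(r))^2|v'(r)|\leq\omega r^kF(v(r))$. Under the last hypothesis of the lemma, $\{u>v(r)\}$ thus has measure $|B_r|$ and perimeter at most $\omega r^k$ for a.e.\ $r$. These sets are nested balls, and we let $r\to1$.
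\end{proof}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $X=L^2((0,1),r^kdr)$. For $f\in X$ set
\[
p_f(r)=\frac1{r^k}\int_0^rf(t)t^kdt,\qquad s_f(r)=\frac1{2r^{n+1}}\int_0^rf(t)(r^2-t^2)t^kdt.
\]
Both are bounded by $C\|f\|r^{1-n/2}$, and
\begin{equation}\label{3.3}
(r^{n+1}s_f)'=r^np_f.
\end{equation}
For a real parameter $\gamma$ let $\chi_\gamma(t)=1-\frac\gamma2(1-t^2)$ and
\begin{equation}\label{3.4}
a_f^\gamma(r)=p_f(r)-\gamma s_f(r)=\frac1{r^k}\int_0^rf(t)\chi_\gamma(t/r)t^kdt.
\end{equation}
Finally, put
\[
\cG(f)=\frac{s_f(1)^2}{n-\beta}+\int_0^1s_f^2r^{n+1}dr,\qquad
\cR(f)=\frac1{\beta(n-\beta)}\int_0^1(a_f^\beta)_-^2r^{n+1}dr.
\]
In mechanical terms, $\omega\cG(f)$ is the compliance of the unit ball under the load $f$, and $-a_f^\beta$ is the derivative of its radial bending moment. Thus $\cR(f)$ measures the failure of that moment to decrease.

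\begin{proposition}\label{P3.1}
For every nonnegative $f\in X$,
\begin{equation}\label{3.5}
\omega\langle f,v\rangle^2\leq\left(\cG(f)+\cR(f)\right)E_\sigma(u).
\end{equation}
If equality holds and $a_f^\beta>0$ on $(0,1)$, then $\{u>0\}$ is a ball of radius $1$ up to a null set.
\end{proposition}

\begin{proof}
Write $p=p_f$, $s=s_f$ and
\[
a=(a_f^\beta)_+,\qquad A(r)=\int_r^1a\,dt,\qquad b(r)=r\,(p(r)-a(r)).
\]
Since $0\leq a\leq p$, the functions $A$ and $b$ are nonnegative and $O(r^{1-n/2})$. We define
\[
P=-A(\rho(u))\,I+\sgn(\Pi:T)\,\frac{b(\rho(u))}k\,\Pi\qquad\text{on }\{\nabla u\neq0\},
\]
and $P=0$ elsewhere.

We first bound the dual energy of $P$. As $|\Pi^\circ|^2=k/n$ and $A,b\geq0$, we have
\[
Q^*(P)\leq\Theta(\rho(u)),\qquad\Theta=\frac{b^2}{n\beta}+\frac{(nA+b)^2}{n(n-\beta)}.
\]
Because $v$ is locally Lipschitz, there is a Borel null set $\mathcal N$ that contains $0$ and all values $v(r)$ for which $v'(r)$ vanishes or does not exist. Now $\nabla u=0$ a.e.\ on $u^{-1}(\mathcal N)$, so equimeasurability gives
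\begin{equation}\label{3.6}
\int Q^*(P)\,dx\leq\int_{\{u\notin\mathcal N\}}\Theta(\rho(u))\,dx\leq\omega\int_{\{v'<0\}}\Theta\,r^kdr.
\end{equation}
Next,
\[
(nA+b)^2r^k=b^2r^k+2nAp\,r^n+(nr^nA^2)',
\]
and $\int_0^1Ap\,r^n=\int_0^1as\,r^{n+1}$ by \eqref{3.3}. Hence
\[
\int_0^1\Theta\,r^kdr=\frac1{\beta(n-\beta)}\int_0^1\left((p-a)^2+2\beta as\right)r^{n+1}dr.
\]
Our choice of $a$ makes the bracket equal to $p^2-a^2=2\beta ps-\beta^2s^2+(a_f^\beta)_-^2$. Since $p=rs'+(n+1)s$, we also have $2\int_0^1ps\,r^{n+1}=s(1)^2+n\int_0^1s^2r^{n+1}$. Therefore
\begin{equation}\label{3.7}
\int_0^1\Theta\,r^kdr=\cG(f)+\cR(f).
\end{equation}

We now bound $\int P:T$ from below. Since $A(\rho(u))=\int_0^1a(r)\mathbf 1_{\{u\geq v(r)\}}dr$, Fubini's theorem and \eqref{3.1} give
\begin{equation}\label{3.8}
-\int_{\{\nabla u\neq0\}}A(\rho(u))\tr T\,dx=\int_0^1a\,F(v)\,dr\geq\omega\int_0^1a|v'|r^kdr.
\end{equation}
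Fubini's theorem applies because $A^2\leq\Theta$. By Lemma \ref{L2.3} and the substitution $t=v(r)$,
\[
\frac1k\int b(\rho(u))|\Pi:T|\,dx\geq\omega\int_0^1b\,r^{n-2}|v'|\,dr=\omega\int_0^1(p-a)|v'|r^kdr.
\]
Adding, and using $v(1)=0$, we obtain
\[
\int P:T\,dx\geq\omega\int_0^1p|v'|r^kdr=\omega\langle f,v\rangle.
\]
The Cauchy--Schwarz inequality, \eqref{3.6} and \eqref{3.7} now give \eqref{3.5}.

If $a_f^\beta>0$, then $a$ and $\Theta$ are positive on $(0,1)$. Equality in \eqref{3.5} then forces $v'<0$ a.e.\ by \eqref{3.6}, and equality a.e.\ in \eqref{3.1} by \eqref{3.8}. So Lemma \ref{L3.1} applies.
\end{proof}

\section{Proofs of Theorems \ref{T3} and \ref{T4}, and of Theorem \ref{T1} when $n\leq5$}

\subsection{Proof of Theorem \ref{T4}}

Let $G$ be the self-adjoint operator on $X$ with $\langle f,Gf\rangle=\cG(f)$. Then $w=Gf$ is given by
\begin{equation}\label{4.1}
w(1)=0,\qquad-\frac{w'(r)}r=\frac{s_f(1)}{n-\beta}+\int_r^1s_f\,dt.
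\end{equation}
Indeed, for $f,g\geq0$ and this $w$, Tonelli's theorem and \eqref{3.3} give
\[
\langle g,w\rangle=-\int_0^1p_gw'r^kdr=\frac{s_f(1)s_g(1)}{n-\beta}+\int_0^1s_fs_gr^{n+1}dr.
\]
Regard $w$ as a radial function on $B_1$. Then $\Delta w=rs_f+nw'/r$, and so
\begin{equation}\label{4.2}
(\Delta w)'=p_f,\qquad\Delta^2w=f,\qquad\Delta w(1)=\beta w'(1).
\end{equation}
When $w$ is smooth, \eqref{1.1} and \eqref{4.2} give $E_\sigma(w)=\omega\langle f,w\rangle$.

\begin{proof}[Proof of Theorem \ref{T4}]
By scaling we may take $R=1$. For $f=1$ we have $p_f=r/n$ and $s_f=r/(n(n+2))$. Thus $a_f^\beta>0$, $\cR(1)=0$ and
\[
\cG(1)=\frac1{n^2(n+2)^2}\left(\frac1{n-\beta}+\frac1{n+4}\right).
\]
For $u\in\cV(\Omega)$, Proposition \ref{P3.1} applied to $|u|$ says that $\|u\|_1^2\leq\omega\cG(1)E_\sigma(u)$. The polynomial $G1$ gives equality on $B_1$. If $C_\sigma(\Omega)=C_\sigma(B_1)$ and $u$ is a maximizer on $\Omega$, then $\{u\neq0\}$ is a unit ball up to a null set, and hence so is $\Omega$.
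\end{proof}

\subsection{The radial eigenfunction}

Put $N=n(n+2)(n+4)$, so that $\|1-r^2\|^2=8/N$. By the Cauchy--Schwarz inequality, $s_f(r)^2\leq\frac2Nr^{2-n}\|f\|^2$. This bound shows that $G$ is compact, and that the integral in $\cG(f)$ is at most $\|f\|^2/(2N)$. Let $\gamma_1\geq\gamma_2$ be the two largest eigenvalues of $G$. Testing with $1-r^2$, and using the min--max principle on the hyperplane $s_f(1)=0$, we get
\begin{equation}\label{4.3}
\gamma_1>\frac2{(n-\beta)N},\qquad\gamma_2\leq\frac1{2N}.
\end{equation}

Since $\cG(|f|)\geq\cG(f)$, there is $U\geq0$ with $\|U\|=1$ and $GU=\gamma_1U$. By \eqref{4.1}, $U=O(r^{1-n/2})$. Also, $f=O(r^{-d})$ with $0\leq d<n$ implies $Gf=O(1+r^{1-d})$. Hence $U$ is bounded, and by \eqref{4.2} it is a smooth radial solution of
\begin{equation}\label{4.4}
\Delta^2U=\gamma_1^{-1}U\ \text{ in }\overline{B_1},\qquad U(1)=0,\qquad\Delta U(1)=\beta U'(1).
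\end{equation}
Consequently $\Lambda_\sigma(B_1)\leq1/\gamma_1$. Moreover \eqref{4.1} gives $U'<0$ on $(0,1]$, and \eqref{4.2} then gives $\Delta U<0$ on $[0,1]$.

The smooth radial solutions of $\Delta^2w=\kappa^4w$ are the linear combinations of $r^{1-n/2}J_{n/2-1}(\kappa r)$ and $r^{1-n/2}I_{n/2-1}(\kappa r)$. A nonzero combination satisfies the boundary conditions in \eqref{4.4} exactly when \eqref{1.2} holds. So $1/\gamma_1=\kappa^4$ for the first positive root $\kappa$.

Set $\beta_*=3$ if $n=3$ or $4$, and $\beta_*=4$ if $n=5$.

\begin{lemma}\label{L4.1}
If $3\leq n\leq5$, then $a_U^{\beta_*}>0$ on $(0,1]$.
\end{lemma}

\begin{proof}
We start with $r=1$. Let $\mu=\gamma_1^{-1/2}$ and $z=-\Delta U-\mu U$. Then $\Delta z=\mu z$ and $z(1)>0$, so $z$ is positive and increasing. Hence $-\Delta U/U=\mu+z/U$ is increasing. Let $\phi>0$ be the first Dirichlet eigenfunction of $B_1$, with eigenvalue $\lambda$. The function $W=r^k(U'\phi-U\phi')$ vanishes at $0$ and at $1$, and
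\[
W'=r^kU\phi\,(\lambda+\Delta U/U).
\]
The last factor is decreasing, so $W\geq0$ and $U/\phi$ is nondecreasing. The function $\chi_{\beta_*}$ changes sign once, from negative to positive, at some $t_0\in(0,1)$. Since $\lambda\langle\phi,1-r^2\rangle=2n\langle\phi,1\rangle$, we obtain
\[
a_U^{\beta_*}(1)=\langle U,\chi_{\beta_*}\rangle\geq\frac{U(t_0)}{\phi(t_0)}\langle\phi,\chi_{\beta_*}\rangle
=\frac{U(t_0)}{\phi(t_0)}\left(1-\frac{n\beta_*}\lambda\right)\langle\phi,1\rangle.
\]
For $n=3,4,5$ the number $\sqrt\lambda$ is the Bessel zero $\pi$, $3.8317\ldots$, $4.4934\ldots$, while $n\beta_*=9$, $12$, $20$. In each case $\lambda>n\beta_*$, so $a_U^{\beta_*}(1)>0$.

Now let $Y=r^{n+1}a_U^{\beta_*}$. From \eqref{3.4},
\[
\frac{Y'}r=r^nU-(\beta_*-2)\int_0^rUt^kdt,\qquad\left(\frac{Y'}r\right)'=r^k\psi,
\]
where $\psi=rU'+(n+2-\beta_*)U$. We have $\psi(0)>0$ and $\psi'=r\Delta U+(4-\beta_*)U'<0$. Thus $Y'/r$, which vanishes at $0$, is positive at first and changes sign at most once. As $Y(0)=0$ and $Y(1)>0$, it follows that $Y>0$ on $(0,1]$.
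\end{proof}

The error $\cR(f)$ need not vanish for a general load. The next lemma shows that the spectral gap of $G$ absorbs it.

\begin{lemma}\label{L4.2}
Suppose that $\beta\leq2$, or that $3\leq n\leq5$ and $\beta\leq\beta_*$. Let $0\neq f\in X$ be nonnegative and nonincreasing. Then
\[
\cG(f)+\cR(f)\leq\gamma_1\|f\|^2,
\]
and equality implies $a_f^\beta>0$ on $(0,1)$.
\end{lemma}

\begin{proof}
If $\beta\leq2$, then $\chi_\beta>0$ on $(0,1]$. So $a_f^\beta>0$ and $\cR(f)=0$, and we are done.

Let $2<\beta\leq\beta_*$ and $\tau=(\beta-2)/(\beta_*-2)\in(0,1]$. Write $f=cU+h$ with $\langle h,U\rangle=0$, so that $c>0$. Since $a_f^2\geq0$,
\begin{equation}\label{4.5}
a_f^\beta=\tau a_f^{\beta_*}+(1-\tau)a_f^2\geq\tau c\,a_U^{\beta_*}+\tau a_h^{\beta_*}.
\end{equation}
By \eqref{3.4}, $|a_h^{\beta_*}|^2\leq r^{2-n}\|\chi_{\beta_*}\|^2\|h\|^2$. Lemma \ref{L4.1} therefore gives
\[
\cR(f)\leq\frac{\tau^2d_n}{4\beta(n-\beta)N}\|h\|^2,
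\]
where
\[
d_n=N\|\chi_{\beta_*}\|^2=(n+2)(n+4)-2(n+4)\beta_*+2\beta_*^2.
\]
That is, $d_3=11$, $d_4=18$ and $d_5=23$. We claim that
\begin{equation}\label{4.6}
\tau^2d_n\leq2\beta(4-n+\beta).
\end{equation}
For $n=3$ the right side exceeds $12$. For $n=4$ we have $\tau=\beta-2\leq\beta/3$, so $18\tau^2\leq2\beta^2$. For $n=5$ the number $\tau=(\beta-2)/2$ is at most $\beta/4$ and at most $(\beta-1)/3$, so $23\tau^2\leq\frac{23}{12}\beta(\beta-1)$. This proves \eqref{4.6}.

By \eqref{4.3}, $\gamma_1-\gamma_2>\frac{4-n+\beta}{2(n-\beta)N}$. Hence $\cR(f)\leq(\gamma_1-\gamma_2)\|h\|^2$, strictly unless $h=0$. Adding $\cG(f)\leq\gamma_1c^2+\gamma_2\|h\|^2$ proves the inequality. In the case of equality $h=0$, and \eqref{4.5} gives $a_f^\beta>0$.
\end{proof}

\subsection{Proofs of Theorem \ref{T3} and of Theorem \ref{T1} when $n\leq5$}

The hypotheses of Theorem \ref{T3} are those of Lemma \ref{L4.2}. By scaling, assume $|\Omega|=|B_1|$. Let $u$ attain $\Lambda_\sigma(\Omega)$, and let $v$ be the radial profile of the symmetrization of $|u|$. We apply Proposition \ref{P3.1} and Lemma \ref{L4.2} with $f=v$:
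\[
\omega\|v\|^4\leq\left(\cG(v)+\cR(v)\right)E_\sigma(u)\leq\gamma_1\|v\|^2E_\sigma(u).
\]
Since $\omega\|v\|^2=\|u\|_2^2$, this gives
\[
\Lambda_\sigma(\Omega)\geq1/\gamma_1\geq\Lambda_\sigma(B_1).
\]
Taking $\Omega=B_1$ shows that $\Lambda_\sigma(B_1)=1/\gamma_1=\kappa^4$. If $\Lambda_\sigma(\Omega)=1/\gamma_1$, then $a_v^\beta>0$ and equality holds in \eqref{3.5}. So $\{u\neq0\}$, and hence $\Omega$, is a ball up to a null set. This proves Theorem \ref{T3}. The choice $\sigma=0$ gives Theorem \ref{T1} for $2\leq n\leq5$. \qed

\section{Existence of an extremal function}

From now on $n\geq6$ and $E(u)=E_0(u)=\int|T|^2$. Let $q_*=\frac{2n}{n-4}$ and $\vartheta=q_*/2>1$, and fix $1\leq q<q_*$. For $0\neq u\in\cH$ define
\[
\mathcal S(u)=\frac{\|u\|_q}{V(u)^{1/q-1/q_*}E(u)^{1/2}}.
\]
This quotient is invariant under dilations and under multiplication by positive constants. It is bounded, by \eqref{2.4} and H\"older's inequality. We rewrite its maximization as a problem with a single constraint, in the manner of Berestycki and Lions \cite{BeL}. Let $g(0)=0$ and $g(t)=t^q-1$ for $t>0$, and put
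\[
J(u)=\int g(u)\,dx=\|u\|_q^q-V(u),\qquad K=\sup_{0\neq u\in\cH}\frac{J(u)}{E(u)^\vartheta}.
\]
With $c_0=\max_{t>0}(t^q-1)t^{-q_*}$ we have
\begin{equation}\label{5.1}
\max_{t>0}\frac{J(tu)}{E(tu)^\vartheta}=c_0\,\mathcal S(u)^{q_*}.
\end{equation}
Hence $0<K<\infty$. We call $0\neq u\in\cH$ \emph{extremal} if $J(u)=KE(u)^\vartheta$. By \eqref{5.1}, the maximizers of $\mathcal S$ are exactly the positive multiples of extremal functions.

\begin{proposition}\label{P5.1}
An extremal function exists.
\end{proposition}

\begin{proof}
We follow the scheme of Brezis and Lieb \cite{BrL}; the additional point is that the limit stays in $\cH$. After dilations we may choose $u_j\in\cH$ with $E(u_j)=1$ and $K/2\leq J(u_j)\to K$. By \eqref{2.4},
\[
V(u_j)\leq\|u_j\|_q^q\leq CV(u_j)^{1-q/q_*},\qquad\frac K2\leq\int_{\{u_j>1\}}u_j^q\leq C|\{u_j>1\}|^{1-q/q_*}.
\]
So $V(u_j)$ is bounded and $|\{u_j>1\}|$ is bounded away from zero. By Lemma \ref{L2.2}, $u_j$ is bounded in $H^1$. Lieb's lemma \cite[Lemma 6]{Li} says that a sequence with these last two properties has a subsequence whose suitable translates converge weakly in $H^1$ to some $u\neq0$. We pass to these translates. We may also assume that $u_j\to u$ a.e.\ and in $L^s_{\rm loc}$ for every $s<q_*$, and that $T_j\rightharpoonup\widetilde T$ in $L^2$. By Fatou's lemma, $V(u)<\infty$.

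We claim that $\nabla u_j\to\nabla u$ in $L^2_{\rm loc}$. By \eqref{2.1}, the fields $u_j\nabla u_j$ are bounded in $W^{1,1}$. Along a subsequence they converge a.e.\ and in $L^1_{\rm loc}$, necessarily to $\nabla(u^2/2)=u\nabla u$. Thus $\nabla u_j\to\nabla u$ a.e.\ on $\{u>0\}$. The functions $|\nabla u_j|^2$ are uniformly integrable by \eqref{2.3}, which gives the convergence on $\{u>0\}$. On the complement $\nabla u=0$ a.e., and \eqref{2.2} gives, for all $\varepsilon,R>0$,
\[
\int_{B_R\cap\{u=0\}}|\nabla u_j|^2\leq\varepsilon\|\tr T_j\|_1+\int_{B_R\cap\{u=0,\ u_j\geq\varepsilon\}}|\nabla u_j|^2\leq C\varepsilon+o(1).
\]
This proves the claim. We can now pass to the limit in \eqref{2.1}. We find that $u\in\cH$ with $T=\widetilde T\,\mathbf 1_{\{u>0\}}$, and $0<E(u)\leq1$.

Let $\zeta$ be smooth with $0\leq\zeta\leq1$, $\zeta=0$ on $B_1$ and $\zeta=1$ outside $B_2$. For $R\geq1$ the functions $w_j=\zeta(x/R)u_j$ belong to $\cH$, and
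\[
E(w_j)^{1/2}\leq\left(1-\int_{B_R}|T_j|^2\right)^{1/2}+\frac CR,
\]
\[
J(u_j)\leq\int_{B_{2R}}u_j^q-|B_R\cap\{u_j>0\}|+J(w_j).
\]
We use $J(w_j)\leq KE(w_j)^\vartheta$, and let first $j\to\infty$ and then $R\to\infty$. The result is
\[
K\leq J(u)+K(1-E(u))^\vartheta\leq K\left(E(u)^\vartheta+(1-E(u))^\vartheta\right).
\]
Since $\vartheta>1$ and $E(u)>0$, this forces $E(u)=1$ and $J(u)=K$.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2} when $n\geq6$}

Write $x=r\theta$ with $r=|x|$. For $u\in\cH$ we decompose $\nabla u$ and $T$ according to $\R^n=\R\theta\oplus\theta^\perp$:
\begin{equation}\label{6.1}
\nabla u=r(\alpha\theta+\xi),\qquad T=\begin{pmatrix}T_0&m^{\mathsf T}\\ m&\alpha I+M\end{pmatrix}.
\end{equation}
Here $\alpha$ and $T_0$ are scalars, $\xi,m\in\theta^\perp$, and $M$ is a symmetric map of $\theta^\perp$. If $u$ is smooth and $\nabla_S$ is the covariant derivative of the unit sphere, then
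\[
\alpha=\frac{u_r}r,\quad\xi=\frac{\nabla_Su}{r^2},\quad T_0=u_{rr},\quad m=\partial_r\left(\frac{\nabla_Su}r\right),\quad M=\frac{\nabla_S^2u}{r^2}.
\]

\subsection{An identity without boundary terms}

\begin{lemma}\label{L6.1}
If $u\in\cH$, then $|\nabla u|/r\in L^2(\R^n)$ and
\begin{equation}\label{6.2}
\int\alpha\tr M\,dx=\int\left(m\cdot\xi+(k-2)|\xi|^2\right)dx.
\end{equation}
\end{lemma}

\begin{proof}
Consider $Z=(x\cdot\nabla u)\nabla u-|\nabla u|^2x$. It satisfies $Z\cdot\nabla u=0$ and $Z\cdot x=-r^4|\xi|^2$. Its formal divergence is
\[
\dv Z=(x\cdot\nabla u)\tr T-Tx\cdot\nabla u-k|\nabla u|^2=r^2\left(\alpha\tr M-m\cdot\xi-k|\xi|^2\right).
\]
For $\delta>0$ the field $\eta_\varepsilon(u)Z/(r^2+\delta)$ is in $W^{1,1}(\R^n)$ by \eqref{2.3}. Since $Z\cdot\nabla u=0$, the derivative of $\eta_\varepsilon$ does not enter its divergence. Letting $\varepsilon\to0$ we get
\begin{equation}\label{6.3}
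\int\left(\frac{\dv Z}{r^2+\delta}+\frac{2r^4|\xi|^2}{(r^2+\delta)^2}\right)dx=0.
\end{equation}
The first expression for $\dv Z$ and the bound $r|\xi|\leq|\nabla u|$ now give
\[
(k-2)\int\frac{|\nabla u|^2}{r^2+\delta}\leq C\int\frac{r|\nabla u||T|}{r^2+\delta}\leq C\|T\|_2\left(\int\frac{|\nabla u|^2}{r^2+\delta}\right)^{1/2}.
\]
So $|\nabla u|/r\in L^2$. Letting $\delta\to0$ in \eqref{6.3} yields \eqref{6.2}.
\end{proof}

\subsection{Conformal deformation of concentric spheres}

Let $g_S$ be the metric of the unit sphere. For each $y\in B_1$ there is a M\"obius transformation $\Psi_y$ of the sphere with
\[
\Psi_y^*g_S=e^{2\ell}g_S,\qquad e^{\ell(y,\theta)}=\frac{\sqrt{1-|y|^2}}{1-y\cdot\theta}.
\]
Put $\Phi_y(r\theta)=r\Psi_y(\theta)$ and $u_y=u\circ\Phi_y^{-1}$.

\begin{lemma}\label{L6.2}
Let $u\in\cH$. Then $u_y\in\cH$, and $J(u_y)$ and $E(u_y)$ are smooth functions of $y\in B_1$. At $y=0$,
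\begin{equation}\label{6.4}
\nabla_yJ(u_y)=k\int g(u)\,\theta\,dx,\qquad\Delta_yJ(u_y)=0,
\end{equation}
and
\begin{equation}\label{6.5}
\begin{split}
\Delta_yE(u_y)=-\int\Big(&4(k-2)\left|m+\tfrac12\xi\right|^2+4(k-4)|M|^2\\
&+(4k^2-23k+22)|\xi|^2\Big)dx.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The map $\Phi_y^{-1}$ is bi-Lipschitz and smooth away from the origin, and its second derivatives are $O(1/r)$. Apply the chain rule to $u\in H^1$ and to $u^2\in W^{2,1}$. It shows that $u_y$ satisfies \eqref{2.1} in $\R^n\setminus\{0\}$, with a field $T_y$ obtained from $T$ and $\nabla u$ by the usual transformation rule for Hessians. By Lemma \ref{L6.1}, $T_y\in L^2$. A point is removable for $W^{1,1}$, so $u_y\in\cH$.

The pullback of the Euclidean metric by $\Phi_y$ is $dr^2+r^2\hat g$, where $\hat g=e^{2\ell}g_S$, and its volume element is $e^{k\ell}dx$. For vectors $e,e'$ tangent to the sphere, the Hessian of a smooth function in this metric has the components
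\[
u_{rr},\qquad\partial_e(u_r-u/r),\qquad\hat\nabla^2u(e,e')+ru_r\,\hat g(e,e'),
\]
where, with $d$ the differential on the sphere,
\[
\hat\nabla^2u=\nabla_S^2u-d\ell\otimes du-du\otimes d\ell+(\nabla_S\ell\cdot\nabla_Su)\,g_S.
\]
These formulas are pointwise linear relations among first and second derivatives, so they apply equally to $\nabla u$ and $T$. In an orthonormal frame, the three blocks of $T_y\circ\Phi_y$ are therefore
\[
T_0,\qquad e^{-\ell}m,\qquad\alpha I+e^{-2\ell}\left(M+L(\nabla_S\ell)\right),
\]
where $L(e)=(e\cdot\xi)I-e\otimes\xi-\xi\otimes e$ for $e\in\theta^\perp$. Consequently $J(u_y)=\int g(u)e^{k\ell}dx$ and
\begin{equation}\label{6.6}
\begin{split}
E(u_y)=\int\Big(&e^{k\ell}(T_0^2+k\alpha^2)+2e^{(k-2)\ell}\left(|m|^2+\alpha\tr(M+L(\nabla_S\ell))\right)\\
&+e^{(k-4)\ell}\left|M+L(\nabla_S\ell)\right|^2\Big)dx.
\end{split}
\end{equation}
All the quantities $\alpha,\xi,T_0,m,M$ are in $L^2$, so we may differentiate under the integral sign.

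We have $\ell=y\cdot\theta+\frac12(y\cdot\theta)^2-\frac12|y|^2+O(|y|^3)$. Hence, at $y=0$ and for every $s>0$,
\[
\nabla_ye^{s\ell}=s\theta,\qquad\Delta_ye^{s\ell}=s(s-k),\qquad\Delta_y\left(e^{s\ell}\nabla_S\ell\right)=\tfrac1s\nabla_S\Delta_ye^{s\ell}=0.
\]
This proves \eqref{6.4}. It also shows that the terms of \eqref{6.6} that are linear in $L$ do not contribute to $\Delta_yE(u_y)$. For the quadratic term, note that $\nabla_S\ell$ is, to first order, the projection of $y$ onto $\theta^\perp$, and that
\[
|L(e)|^2=2|e|^2|\xi|^2+(k-2)(e\cdot\xi)^2.
\]
Thus $\Delta_y|L(\nabla_S\ell)|^2=2(3k-2)|\xi|^2$ at $y=0$. Altogether,
\[
\Delta_yE(u_y)=\int\left(-4(k-2)(|m|^2+\alpha\tr M)-4(k-4)|M|^2+2(3k-2)|\xi|^2\right)dx.
\]
By \eqref{6.2}, we may replace $|m|^2+\alpha\tr M$ by $|m+\frac12\xi|^2+(k-\frac94)|\xi|^2$ in this integral. Since $(k-2)(4k-9)-2(3k-2)=4k^2-23k+22$, we obtain \eqref{6.5}.
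\end{proof}

The three coefficients in \eqref{6.5} are positive for $k\geq5$; the last one equals $7$ at $k=5$ and increases with $k$. This is where the assumption $n\geq6$ enters.

\begin{proposition}\label{P6.1}
If $u$ is extremal, then $\{u>0\}$ is a ball $B$ up to a null set, $u$ is radial about the center of $B$, and $u\in\cV(B)$ with $D^2u=T$ in $B$.
\end{proposition}

\begin{proof}
Since $g(u)\in L^1$, the vector field
\[
\Gamma(z)=\int g(u(x))\,\frac{z-x}{|z-x|}\,dx
\]
is continuous, and $\Gamma(z)\cdot z/|z|\to J(u)>0$ as $|z|\to\infty$. By Brouwer's theorem it has a zero, which we take as the origin. Then \eqref{6.4} says that $\nabla_yJ(u_y)=0$ and $\Delta_yJ(u_y)=0$ at $y=0$.

The function $KE(u_y)^\vartheta-J(u_y)$ is nonnegative and vanishes at $y=0$. Its gradient vanishes there, so $\nabla_yE(u_y)=0$ at $y=0$. Its Laplacian is nonnegative there, and it follows that $\Delta_yE(u_y)\geq0$ at $y=0$. By \eqref{6.5}, $\xi=0$ a.e. So $u$ is radial.

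The profile $u(r)$ is continuous on $(0,\infty)$. Where it is positive, $u'$ is locally absolutely continuous and $|T|^2=(u'')^2+k(u'/r)^2$. Let $(r_1,r_2)$ be a component of $\{r>0:u(r)>0\}$; it is bounded because $V(u)<\infty$. Near a nonzero endpoint $u'$ is bounded, so $u$ and $uu'$ tend to zero there. Hence $u_1=u\mathbf 1_{\{r_1<r<r_2\}}$ and $u_2=u-u_1$ both belong to $\cH$, and
\[
K(E(u_1)+E(u_2))^\vartheta=J(u_1)+J(u_2)\leq K\left(E(u_1)^\vartheta+E(u_2)^\vartheta\right).
\]
As $\vartheta>1$, this forces $u_2=0$.

Suppose that $r_1>0$. Then $u$ takes its maximum at some $r_0\in(r_1,r_2)$. We have $u'(r_0)=0$, and $u(r_0)>1$ because $J(u)>0$. Replace $u$ by the constant $u(r_0)$ on $B_{r_0}$. The new function lies in $\cH$, has no larger energy and has strictly larger $J$, which is impossible. Hence $r_1=0$, and we put $B=B_{r_2}$.

Finally, $u\in H^1_0(B)$ because $u\in H^1(\R^n)$ vanishes outside $B$. Also $D^2u=T\in L^2$ in $B\setminus\{0\}$. The origin is removable for $H^1$, so $u\in H^2(B)$.
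\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{T2}]
Let first $q<q_*$, and let $\mathcal S_*$ be the supremum of $\mathcal S$. By Lemma \ref{L2.1}, every $u\in\cV(\Omega)$ satisfies
\begin{equation}\label{6.7}
\|u\|_q\leq\mathcal S_*V(|u|)^{1/q-1/q_*}\|D^2u\|_2\leq\mathcal S_*|\Omega|^{1/q-1/q_*}\|D^2u\|_2.
\end{equation}
By Propositions \ref{P5.1} and \ref{P6.1}, a translate of a dilate of an extremal function lies in $\cV(\Omega^\#)$ and gives equality throughout. Therefore
\[
S_q(\Omega)\leq\mathcal S_*|\Omega|^{1/q-1/q_*}=S_q(\Omega^\#).
\]
Suppose that equality holds, and let $u$ attain $S_q(\Omega)$. Then both inequalities in \eqref{6.7} are equalities. So a multiple of $|u|$ is extremal and $V(|u|)=|\Omega|$. By Proposition \ref{P6.1}, $\Omega$ is a ball up to a null set.

It remains to consider the critical exponent. For $u\in\cV(\Omega)$ and $q<q_*$, the result just proved and H\"older's inequality on $\Omega^\#$ give
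\[
\|u\|_q\leq S_q(\Omega^\#)\|D^2u\|_2\leq|\Omega|^{1/q-1/q_*}S_{q_*}(\Omega^\#)\|D^2u\|_2.
\]
Letting $q\to q_*$ gives $S_{q_*}(\Omega)\leq S_{q_*}(\Omega^\#)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} when $n\geq6$]
Since $\Lambda_0(\Omega)=S_2(\Omega)^{-2}$, the inequality and its equality case are contained in Theorem \ref{T2}. By Proposition \ref{P6.1}, $\Lambda_0(B_1)$ is attained by a radial function. By \eqref{1.1} and elliptic regularity, this function is a smooth solution of $\Delta^2u=\Lambda_0(B_1)u$ with the boundary conditions in \eqref{4.4} for $\beta=n-1$. So $\Lambda_0(B_1)$ is the lowest radial eigenvalue, which was identified with $\kappa^4$ in Section 4.2.
\end{proof}

\end{document}
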